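\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\title{Class groups of threefold hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{The ground field is $\mathbb{C}$. Cohomology has rational coefficients unless stated otherwise, and Tate twists are omitted.}

\begin{document}

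\begin{abstract}
We show that the class group of a hypersurface of degree $d$ in $\PP^4$ with canonical singularities has rank at most $11(d-1)^2$, which is the optimal order of growth. For nodal hypersurfaces we obtain a sharp inequality between this rank and the number of nodes. Both results follow from a quadratic inequality between the intersection Betti numbers of an arbitrary projective variety and of its linear sections.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

The Lefschetz theorems (see \cite{BBD82}, \cite{GM88}) give linear inequalities between the Betti numbers of a projective variety and those of its linear sections. We find a quadratic inequality between the same numbers, and we use it to count divisors on singular hypersurfaces.

Let $X\subset\PP^N$ be an irreducible projective variety of dimension $n$, with arbitrary singularities. Let $X_k$ be its general linear section of dimension $k$. For $0\leqslant k\leqslant n$ put
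$$
b_k=\dim\IH^k(X),\qquad p_k=b_k-b_{k-2},\qquad v_k=\dim\IH^k(X_k)-b_k,\qquad c_k=v_k+v_{k-1},
$$
where $\IH$ is intersection cohomology, and numbers with negative indices are zero. Thus $p_k$ is the dimension of the primitive cohomology, and $v_k$ is that of the vanishing cohomology. All these numbers are non-negative, and $v_n=0$.

\begin{theorem}
\label{theorem:main}
For every $k=1,\ldots,n-1$, one has
$$
\big(c_{k-1}+p_k\big)\big(c_{k+1}+p_{k+1}\big)\leqslant c_k^2.
$$
\end{theorem}

Equality holds for all smooth hypersurfaces. The closest earlier inequality known to us is the log-concavity of polar degrees, which comes from the Khovanskii--Teissier inequalities (see \cite{Za12}, \cite{Hu12}). The essential new feature of Theorem~\ref{theorem:main} is the term $p_k$: the gap in log-concavity bounds the primitive cohomology below the middle degree.

Now let $X$ be a hypersurface in $\PP^4$ of degree $d\geqslant 2$ with canonical (equivalently, rational) singularities, which need not be isolated. Put $a=d-1$ and
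$$
\delta=\mathrm{rk}\,\mathrm{Cl}(X)-1.
$$
The number $\delta$ is called the defect of $X$. It measures how far $X$ is from being factorial.

\begin{remark}
\label{remark:Betti}
Let $\widetilde{X}\to X$ be a resolution that is an isomorphism over the smooth locus $X^{\circ}$. Then $h^1(\mathcal{O}_{\widetilde{X}})=h^2(\mathcal{O}_{\widetilde{X}})=0$ and $h^3(\mathcal{O}_{\widetilde{X}})=\binom{a}{4}$. By the decomposition theorem, $\IH^k(X)$ is a direct summand of $H^k(\widetilde{X})$, and both groups have the same image in $H^k(X^{\circ})$. Hence
\begin{itemize}
\item $p_1=0$;
\item $p_2=\delta$, since $\IH^2(X)$ injects into $H^2(X^{\circ})$ by the normality of $X$, and the kernel of the map $\mathrm{Pic}(\widetilde{X})\otimes\QQ=H^2(\widetilde{X})\to H^2(X^{\circ})$ is spanned by the exceptional divisors;
\item $p_3\geqslant 2\binom{a}{4}$, since the kernel of $H^3(\widetilde{X})\to H^3(X^{\circ})$ is a Hodge substructure without classes of type $(3,0)$.
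\end{itemize}
\end{remark}

\begin{example}
\label{example:planes}
Take general linear forms $l_1,\ldots,l_d,m_1,\ldots,m_d$, and define $X$ by
$$
l_1l_2\cdots l_d+m_1m_2\cdots m_d=0.
$$
Its singular points are the $\binom{d}{2}^2$ nodes $l_i=l_{i'}=m_j=m_{j'}=0$. Let $\Pi_{ij}$ be the plane $l_i=m_j=0$. The divisor $\sum n_{ij}\Pi_{ij}$ is Cartier only if $n_{ij}+n_{i'j'}=n_{ij'}+n_{i'j}$ for all indices. So $\delta\geqslant(d-1)^2$.
\end{example}

Theorem~\ref{theorem:main} shows that this example has the largest possible order of growth.

\begin{theorem}
\label{theorem:rank}
The rank of the group $\mathrm{Cl}(X)$ is at most $11(d-1)^2$.
\end{theorem}

\begin{proof}
The section $X_1$ is a smooth plane curve, so that $c_0=a$ and $c_1=a^2$. For $k=1$, Theorem~\ref{theorem:main} gives $0\leqslant c_2\leqslant a^3-\delta$. For $k=2$, it then gives
\begin{equation}
\label{equation:threefold}
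\big(a^2+\delta\big)\big(v_2+p_3\big)\leqslant\big(a^3-\delta\big)^2.
\end{equation}
Assume that $\delta\geqslant 11a^2$. Then $a\geqslant 11$. Since $p_3\geqslant 2\binom{a}{4}$, we get
$$
(a-1)(a-2)(a-3)\leqslant a(a-11)^2.
$$
This is absurd, as the left hand side exceeds $a(a-3)^2$.
\end{proof}

Restriction to a hyperplane section gives the classical bound $\mathrm{rk}\,\mathrm{Cl}(X)\leqslant(2d^3-6d^2+7d)/3$. As far as we know, no bound of smaller order was available, even for nodal hypersurfaces. For terminal quartics, the sharp bound $16$ is due to Kaloghiros \cite{Ka11}. We do not claim that the constant $11$ is optimal.

\begin{theorem}
\label{theorem:nodes}
If the singular locus of $X$ consists of $\nu$ nodes, then
$$
2\nu\Big(\delta+(d-1)^2\Big)\geqslant d^2(d-1)^2\delta.
$$
In particular, one has $\nu\geqslant d^2\delta/24$.
\end{theorem}

\begin{proof}
The surface $X_2$ is smooth. The Euler characteristic of $\IH^*(X)$ exceeds that of a smooth hypersurface of degree $d$ by $2\nu$. Therefore
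\begin{equation}
\label{equation:nodal}
v_2=a^3-a^2+a-\delta,\qquad p_3=a^4-a^3+a^2-a-2\nu+2\delta.
\end{equation}
So \eqref{equation:threefold} reads $(a^2+\delta)(a^4-2\nu+\delta)\leqslant(a^3-\delta)^2$, which is the first assertion. The second one follows, because $\delta+a^2\leqslant 12a^2$ by Theorem~\ref{theorem:rank}.
\end{proof}

The first inequality is sharp in every degree. It is an equality for
\begin{itemize}
\item the hypersurface in Example~\ref{example:planes}, which thus has $\delta=(d-1)^2$;
\item the Segre cubic, where $\nu=10$ and $\delta=5$;
\item the Burkhardt quartic, where $\nu=45$ and $\delta=15$.
\end{itemize}

Cheltsov proved in \cite{Ch10} that $\nu\geqslant(d-1)^2$ if $\delta\geqslant 1$, and Kloosterman described in \cite{Kl22} the non-factorial hypersurfaces with $\nu\leqslant 2(d-1)(d-2)$ for $d\geqslant 7$. For $\delta=1$, Theorem~\ref{theorem:nodes} gives only about half of Cheltsov's bound. It improves that bound for every $\delta\geqslant 2$, and it shows that each independent divisor class requires a further fixed multiple of $d^2$ nodes.

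Varchenko proved in \cite{Va83} that $\nu$ is at most the Arnold number
$$
A(d)=\binom{2d}{4}-5\binom{d+1}{4}=\frac{a^4+a^2}{2}-\binom{a}{4}.
$$
This bound is attained for $d\leqslant 4$. We can improve it in all other degrees.

\begin{corollary}
\label{corollary:Varchenko}
If $d\geqslant 5$, then $\nu<A(d)$. Moreover, one has
$$
\nu<A(d)-\frac{(d-1)^3}{2}+11(d-1)^2.
$$
A nodal sextic threefold has at most $310$ nodes, whereas $A(6)=320$.
\end{corollary}

\begin{proof}
By \eqref{equation:nodal}, the inequality $p_3\geqslant 2\binom{a}{4}$ means that
$$
\nu\leqslant A(d)-\frac{a^3+a}{2}+\delta.
$$
Together with Theorem~\ref{theorem:rank}, this gives the second assertion. If $\nu=A(d)$, then $\delta\geqslant(a^3+a)/2$, and Theorem~\ref{theorem:nodes} gives $2\nu\geqslant a^4+a^2$. Then $\binom{a}{4}=0$, so that $d\leqslant 4$. If $d=6$, then $\delta\leqslant 105$ and $(25+\delta)(115-\delta)\leqslant(125-\delta)^2$ by \eqref{equation:threefold} and \eqref{equation:nodal}. Hence $\delta\leqslant 55$ and $\nu\leqslant 310$.
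\end{proof}

\begin{remark}
\label{remark:higher}
Let $X\subset\PP^{n+1}$ be a hypersurface of degree $d$ with any isolated singularities, where $n\geqslant 2$. Put $\delta=\dim H^{n+1}(X)-\dim H^{n-1}(X)$. Let $e$ be the sum, over all singular points, of the Milnor number and the $(n-1)$-th Betti number of the link. Then $p_{n-1}=\delta$, and the Euler characteristic of $\IH^*(X)$ differs from that of a smooth hypersurface by $(-1)^{n+1}e$. Hence
$$
c_{n-2}=a^{n-1},\qquad c_{n-1}=a^n-\delta,\qquad c_n+p_n=a^{n+1}-e+\delta,
$$
and Theorem~\ref{theorem:main} gives $e(\delta+a^{n-1})\geqslant d^2a^{n-1}\delta$.
\end{remark}

To prove Theorem~\ref{theorem:main}, we apply the Hodge--Riemann relations on the blow up of $\PP^2\times\PP^2$ along the diagonal, with coefficients in the vanishing cohomology of a net of hyperplane sections. The idea of using the Hodge index theorem on a fibre product over $\PP^2$ appears in Kulikov's work on the Chisini conjecture \cite{Ku99}.

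\section{The proof}
\label{section:proof}

Let $X\subset\PP^N$ be an irreducible projective variety of dimension $n\geqslant 2$. We may assume that $N>n$. Replacing $X$ by $X_{k+1}$ does not change $c_{k-1}$, $c_k$, $p_k$ and $c_{k+1}+p_{k+1}$, by the weak Lefschetz theorem. So it suffices to treat the case $k=n-1$, which reads
\begin{equation}
\label{equation:goal}
\big(v_{n-1}+p_n\big)\big(v_{n-2}+v_{n-3}+p_{n-1}\big)\leqslant\big(v_{n-1}+v_{n-2}\big)^2.
\end{equation}

For a local system $\cL$ on a smooth dense open subset of a variety $T$, we write $\cI_T(\cL)$ for the intersection complex that restricts to $\cL$ in degree $0$. Its restriction to a subvariety transversal to an adapted Whitney stratification is again an intersection complex, and the restriction of classes is compatible with the Poincar\'e pairings (see \cite{GM83}). By a \emph{variation} we mean a polarized variation of rational Hodge structures with quasi-unipotent local monodromy.

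We need two known results. The first is due to Saito \cite{Sa88}, \cite{Sa90} (cf. \cite{BBD82}).

\begin{theorem}
\label{theorem:Saito}
Let $T$ be an irreducible projective variety, and let $\cL$ be a variation of weight $w$ on a smooth dense open subset of $T$. Then
\begin{itemize}
\item the group $\IH^k(T,\cL)$ has a pure Hodge structure of weight $k+w$, and Poincar\'e duality, the hard Lefschetz theorem and the Hodge--Riemann relations hold for every ample class;
\item for a projective morphism $f$, the complex $Rf_*\cI_T(\cL)$ is a direct sum of shifted intersection complexes of variations, and this holds in the derived category of mixed Hodge modules.
\end{itemize}
\end{theorem}

The second is due to Brylinski \cite[\S5]{Br86}. Let $\check{\PP}^N$ be the dual projective space, and let $\phi$ and $\psi$ be the projections of the incidence variety to $\PP^N$ and $\check{\PP}^N$, respectively.

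\begin{theorem}
\label{theorem:Brylinski}
For a perverse sheaf $K$ on $\PP^N$ with complex coefficients, the perverse cohomology sheaves of $R\psi_*\phi^*K[N-1]$ in non-zero degrees are constant. The one in degree zero defines an equivalence between the categories of perverse sheaves modulo constant ones on $\PP^N$ and on $\check{\PP}^N$.
\end{theorem}

The perverse sheaf $\cI_X(\mathbb{C})[n]$ is simple and non-constant. Hence these theorems give
\begin{equation}
\label{equation:Radon}
R\psi_*\phi^*\cI_X(\QQ)\cong\cA[1-n]\oplus\bigoplus_i\QQ^{\kappa_i}[-i],\qquad \cA=\cI_Y(\cL)\big[-\mathrm{codim}\,Y\big],
\end{equation}
where $Y\subseteq\check{\PP}^N$ is an irreducible subvariety, and $\cL$ is a variation on an open subset of $Y$ such that
\begin{itemize}
\item the local system $\cL$ is absolutely irreducible,
\item if $Y=\check{\PP}^N$, then $\cL$ is non-trivial.
\end{itemize}
Both properties persist on general linear sections of $Y$ of positive dimension, by the Lefschetz theorem for fundamental groups \cite{GM88}.

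Fix a general plane $P\subset\check{\PP}^N$ and a general line $\ell\subset P$. Let $r$ be the rank of $\cA$ at a general point of $\check{\PP}^N$, and put
$$
m=\dim H^1(\ell,\cA),\qquad h_1=\dim H^1(P,\cA),\qquad h_2=\dim H^2(P,\cA).
$$

\begin{lemma}
\label{lemma:numbers}
One has $r=v_{n-1}$, $m=p_n+v_{n-2}$, $h_1=p_n$ and $h_2=p_{n-1}+v_{n-3}$.
\end{lemma}

\begin{proof}
Let $\Lambda_j\subset\check{\PP}^N$ be a general linear subspace of dimension $j\leqslant 2$, and let $B\subset\PP^N$ be its base locus. The map $\psi^{-1}(\Lambda_j)\to\PP^N$ has fibre $\PP^j$ over $B$ and $\PP^{j-1}$ elsewhere. Powers of the hyperplane class of $\Lambda_j$ map $\bigoplus_{i=0}^{j-1}\QQ[-2i]$ to the direct image of $\QQ$, with cone $\QQ_B[-2j]$. This triangle splits, because $H^*_B(\PP^N)$ vanishes in odd degrees.

Let $f_k$ and $g_j$ be the Poincar\'e polynomials of $\IH^*(X_k)$ and $H^*(\Lambda_j,\cA)$, where $f_{-1}=0$, and put $\kappa=\sum\kappa_it^i$. The projection formula and \eqref{equation:Radon} give
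$$
t^{n-1}g_j+\kappa\sum_{i=0}^{j}t^{2i}=f_n\sum_{i=0}^{j-1}t^{2i}+t^{2j}f_{n-j-1}.
$$
We compare coefficients, using the weak Lefschetz theorem and Poincar\'e duality.

For $j=0$ we have $g_0=r$. So $\kappa_i=\kappa_{2n-2-i}=b_i$ for $i\leqslant n-2$, and $r+\kappa_{n-1}=v_{n-1}+b_{n-1}$.

For $j=1$ we have $H^0(\ell,\cA)=0$. The coefficients of $t^{n-1}$ give $\kappa_{n-1}=b_{n-1}$, so that $r=v_{n-1}$. The coefficients of $t^n$ give $m+2b_{n-2}=b_n+v_{n-2}+b_{n-2}$.

For $j=2$, the coefficients of $t^n$ and $t^{n+1}$ give
$$
h_1+2b_{n-2}+b_{n-4}=b_n+b_{n-2}+b_{n-4},\qquad h_2+b_{n-1}+2b_{n-3}=2b_{n-1}+v_{n-3}+b_{n-3}.\qedhere
$$
\end{proof}

Thus \eqref{equation:goal} is the inequality
\begin{equation}
\label{equation:plane}
\big(r+h_1\big)\big(m-h_1+h_2\big)\leqslant\big(r+m-h_1\big)^2.
\end{equation}

\begin{lemma}
\label{lemma:support}
If $Y\ne\check{\PP}^N$, then \eqref{equation:plane} holds.
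\end{lemma}

\begin{proof}
Here $r=0$, so we may assume that $h_1\ne 0$. Then $Y\cap P$ is an irreducible curve, on which $\cL$ has a non-zero section. Hence $\cL$ is trivial of rank one there. So $h_1=1$, the curve has degree $m$, and its normalization has genus $h_2/2$. Now \eqref{equation:plane} is the bound $h_2\leqslant(m-1)(m-2)$ for the genus of a plane curve.
\end{proof}

From now on, we regard $\cL$ as a non-trivial absolutely irreducible variation of rank $r$ on a dense open subset $U\subset P$. We have $h_i=\dim\IH^i(P,\cL)$ and $m=\dim\IH^1(\ell,\cL)$, while
$$
\IH^0(P,\cL)=\IH^4(P,\cL)=\IH^0(\ell,\cL)=\IH^2(\ell,\cL)=0.
$$
Put $\cM=\cL\boxtimes\cL^{\vee}$. This is a variation of weight $0$ on $U\times U$, and its restriction to the diagonal is $\mathrm{End}(\cL)$.

\begin{lemma}
\label{lemma:diagonal}
Let $T$ be $P$ or $\ell$, put $t=\dim T$, and let $\Delta_T\subset T\times T$ be the diagonal. There is a unique morphism
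$$
\QQ_{\Delta_T}[-2t]\longrightarrow\cI_T(\cL)\boxtimes\cI_T(\cL^{\vee})
$$
that restricts over $U\times U$ to the Gysin map with coefficient $\mathrm{id}\in\mathrm{End}(\cL)$. Let $[\Delta_T]$ be its cohomology class. The K\"unneth components of $[\Delta_T]$ are, up to sign, the identity tensors in
$$
\IH^i(T,\cL)\otimes\IH^{2t-i}(T,\cL^{\vee})=\mathrm{End}\big(\IH^i(T,\cL)\big).
$$
\end{lemma}

\begin{proof}
Put $K=\cI_T(\cL)[t]$, and let $DK$ be its Verdier dual. The $!$-restriction of $K\boxtimes DK$ to the diagonal is $R\mathcal{H}om(K,K)$. So the morphisms in question form the space $\mathrm{End}(K)$, which is detected over $U$. The morphism that corresponds to the identity is dual to the evaluation map from $K\otimes DK$ to the dualizing complex, and this map defines the Poincar\'e pairing.
\end{proof}

\begin{remark}
\label{remark:identity}
Let $W$ be a vector space with a non-degenerate symmetric or skew-symmetric form. For the induced form on $W\otimes W^*$, the identity tensor has square $\pm\dim W$. We shall determine all such signs from the Hodge--Riemann relations.
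\end{remark}

Let $\pi\colon Z\to P\times P$ be the blow up of $\Delta=\Delta_P$, and let $E$ be its exceptional divisor. Then $Z$ consists of the triples $(x,y,\ell')$ such that $\ell'\subset P$ is a line through $x$ and $y$. Let $H_1$, $H_2$ and $L$ be the pull backs of the class of a line under the three projections. These classes are nef, and
\begin{equation}
\label{equation:relations}
E=H_1+H_2-L,\qquad H_iL=H_i^2+L^2,\qquad H_1\big\vert_E=H_2\big\vert_E.
\end{equation}
The middle relation is pulled back from the flag variety of $P$. Put
$$
\cI=\cI_{P\times P}(\cM)=\cI_P(\cL)\boxtimes\cI_P(\cL^{\vee}),\qquad \cJ=\cI_Z(\cM).
$$
We write $\IH^k(P\times P)$ and $\IH^k(Z)$ for the cohomology of these complexes.

\begin{lemma}
\label{lemma:decomposition}
One has $R\pi_*\cJ=\cI\oplus\cN$, where $\cN[4]$ is a semisimple perverse sheaf supported on $\Delta=P$, and $\cN\vert_U=\mathrm{End}(\cL)[-2]$.
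\end{lemma}

\begin{proof}
The restriction of $\cJ[4]$ to $E$ lies in ${}^pD^{\leqslant-1}$, and the fibres of $E\to\Delta$ are curves. Hence $R\pi_*\cJ[4]$ lies in ${}^pD^{\leqslant 0}$. Being self-dual, it is perverse, and it is semisimple by Theorem~\ref{theorem:Saito}. The description of $\cN\vert_U$ is the usual blow up formula.
\end{proof}

This decomposition by supports is canonical and is orthogonal for the Poincar\'e pairing. It gives mutually adjoint morphisms of Hodge structures $\pi^*$ and $\pi_*$, which commute with $H_1$ and $H_2$ and satisfy $\pi_*\pi^*=\mathrm{id}$. We identify $\IH^*(P\times P)$ with its image under $\pi^*$.

The section $\mathrm{id}\in\mathrm{End}(\cL)$ defines a direct summand $\QQ_{\Delta}[-2]$ of $\cN$. By adjunction we get a morphism
$$
\rho\colon\QQ_E[-2]\longrightarrow\cJ,
$$
which over $U\times U$ is the Gysin map of $E$ with coefficient $\mathrm{id}$. Put $\varepsilon=\rho(1)\in\IH^2(Z)$. The summands of $\cN$ with proper support in $\Delta$ have no cohomology in degrees at most $2$, and $H^0(U,\mathrm{End}(\cL))=\QQ$. Therefore
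\begin{equation}
\label{equation:low}
\IH^0(Z)=0,\qquad \IH^2(Z)=\IH^2(P\times P)\oplus\QQ\varepsilon,\qquad \pi_*\varepsilon=0.
\end{equation}
In particular, the class $\varepsilon$ has type $(1,1)$.

For $T=Z$ or $T=P\times P$, let $\Hdg^k(T)$ be the space of real classes of type $(k,k)$ in $\IH^{2k}(T)\otimes\mathbb{R}$, and let $\omega$ be an ample class on $T$. All classes in $\IH^2(T)$ are primitive, because $\IH^0(T)=0$. So by the Hodge--Riemann relations we can fix the sign of the Poincar\'e pairing $\langle\ ,\ \rangle$, in the same way for both $T$ and all $\omega$, so that it is
\begin{itemize}
\item positive definite on $\omega\cdot\Hdg^1(T)$,
\item negative definite on its orthogonal complement, the primitive part of $\Hdg^2(T)$.
\end{itemize}
Thus the positive index of $\Hdg^2(T)$ is $\dim\Hdg^1(T)$. Comparing the two cases by \eqref{equation:low}, we obtain the following fact.

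\begin{corollary}
\label{corollary:index}
The pairing on $\Theta=\Hdg^2(Z)\cap\ker\pi_*$ has positive index one.
\end{corollary}

Let $F=\ell\times\ell$ be the fibre of the third projection of $Z$ over the general line $\ell$. Its class is $L^2$. The complex $\cJ\vert_F$ is $\cI_{\ell}(\cL)\boxtimes\cI_{\ell}(\cL^{\vee})$, which is also the restriction of $\cI$ to $\ell\times\ell\subset P\times P$. An endomorphism of this complex is determined on a dense open set, so $\pi^*$ commutes with restriction to $\ell\times\ell$. Hence
\begin{equation}
\label{equation:restriction}
\big\langle\xi,\xi'L^2\big\rangle=\big\langle\xi\vert_F,\xi'\vert_F\big\rangle=\big\langle\xi,\xi'H_1H_2\big\rangle\quad\text{for all}\ \xi,\xi'\in\IH^2(P\times P),
\end{equation}
and the first equality holds for all classes in $\IH^2(Z)$.

\begin{lemma}
\label{lemma:epsilon}
One has $\varepsilon\vert_F=[\Delta_{\ell}]$ and $\pi_*(\varepsilon L)=[\Delta]$.
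\end{lemma}

\begin{proof}
The surface $F$ meets $E$ transversally along $\Delta_{\ell}$. So $\rho\vert_F$ is the morphism in Lemma~\ref{lemma:diagonal}. The class $\pi_*(\varepsilon L)$ is defined by the composition
$$
\QQ_{\Delta}[-4]\stackrel{L}{\longrightarrow}R\pi_*\QQ_E[-2]\stackrel{\rho}{\longrightarrow}R\pi_*\cJ\longrightarrow\cI.
$$
Since $L$ has degree one on the fibres of $E\to\Delta$, this composition restricts over $U\times U$ to the Gysin map with coefficient $\mathrm{id}$. So Lemma~\ref{lemma:diagonal} applies again.
\end{proof}

Put $V=\IH^1(P,\cL)$ and $W=\IH^1(\ell,\cL)$. By the hard Lefschetz theorem, restriction identifies $V$ with a Hodge substructure of $W$ on which the Poincar\'e pairing is non-degenerate. So $\IH^2(P\times P)=V\otimes V^*$ is a non-degenerate subspace of $\IH^2(F)=W\otimes W^*$. Let
$$
\gamma\in\Hdg^1(P\times P)
$$
be the orthogonal projection of $[\Delta_{\ell}]$ to this subspace. Up to sign, it is the identity tensor of $V$. By Lemma~\ref{lemma:epsilon} and \eqref{equation:restriction}, we have
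\begin{equation}
\label{equation:gamma}
\big\langle\varepsilon,\xi L^2\big\rangle=\big\langle\gamma,\xi H_1H_2\big\rangle\quad\text{for all}\ \xi\in\IH^2(P\times P).
\end{equation}

\begin{lemma}
\label{lemma:table}
One has $\gamma H_i^2=0$ and $\langle\varepsilon,\gamma H_iH_j\rangle=0$. Moreover,
$$
\big\langle\varepsilon,\varepsilon H_1^2\big\rangle=r,\qquad
\big\langle\varepsilon,\varepsilon L^2\big\rangle=m,\qquad
\big\langle\varepsilon,\gamma L^2\big\rangle=\big\langle\gamma,\gamma L^2\big\rangle=\big\langle\gamma,\gamma H_1H_2\big\rangle=h_1.
$$
\end{lemma}

\begin{proof}
The first two equalities hold because $\IH^5(P,\cL)=0$ and $\pi_*\varepsilon=0$.

Let $\rho^{\vee}\colon\cJ\to\QQ_E$ be the morphism dual to $\rho$. The composition $\rho^{\vee}\rho$ is multiplication by a class in $H^2(E)$, and $\langle\varepsilon,\varepsilon H_1^2\rangle$ is, up to sign, the degree of this class on a fibre of $E\to\Delta$. Take a fibre over a point of $U$. The divisor $E$ has degree $-1$ on it, and $\mathrm{id}\in\mathrm{End}(\cL)$ has square $\pm r$. So $\langle\varepsilon,\varepsilon H_1^2\rangle=\pm r$.

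By Lemma~\ref{lemma:epsilon} and Remark~\ref{remark:identity}, we have $\langle\varepsilon,\varepsilon L^2\rangle=\pm m$ and $\langle\gamma,\gamma L^2\rangle=\pm h_1$. All three signs are positive. Indeed, we have $\langle\xi,\xi\omega^2\rangle\geqslant 0$ for $\xi\in\Hdg^1(Z)$ and ample $\omega$, and hence also for nef $\omega$. The remaining equalities follow from \eqref{equation:restriction} and \eqref{equation:gamma}.
\end{proof}

\begin{lemma}
\label{lemma:square}
One has $\langle[\Delta],[\Delta]\rangle=2h_1-h_2$.
\end{lemma}

\begin{proof}
Let $\theta$ be the K\"unneth component of $[\Delta]$ in $\IH^2(P,\cL)\otimes\IH^2(P,\cL^{\vee})$. It has type $(2,2)$ and is annihilated by $H_1$ and $H_2$. So it is primitive, and $\langle\theta,\theta\rangle=-h_2$ by Remark~\ref{remark:identity}.

Take $\xi\in\IH^2(P\times P)$. Then $\xi H_i^2=0$. Using Lemma~\ref{lemma:epsilon}, \eqref{equation:relations} and \eqref{equation:gamma}, we get
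$$
\big\langle[\Delta],\xi H_i\big\rangle=\big\langle\varepsilon,\xi H_iL\big\rangle=\big\langle\varepsilon,\xi L^2\big\rangle=\big\langle\gamma(H_1+H_2),\xi H_i\big\rangle.
$$
The classes $\xi H_1$ and $\xi H_2$ span the other two K\"unneth summands of $\IH^4(P\times P)$, whose sum is non-degenerate and orthogonal to $\theta$. Hence $[\Delta]=\theta+\gamma(H_1+H_2)$, and Lemma~\ref{lemma:table} gives the result.
\end{proof}

\begin{lemma}
\label{lemma:exceptional}
One has $\pi_*(\gamma E)=0$.
\end{lemma}

\begin{proof}
Multiplication by the class of $E$ factors through restriction to $E$. So the morphism $\pi_*\circ E\circ\pi^*\colon\cI\to\cI[2]$ factors through a complex supported on $\Delta$. Thus it comes from an element of
$$
\mathrm{Hom}\big(\iota^*\cI,\iota^!\cI[2]\big),
$$
where $\iota\colon\Delta\to P\times P$ is the inclusion. The complex $\cI_P(\cL)$ has cohomology sheaves only in degrees $0$ and $1$, and the latter has finite support. Therefore $\iota^*\cI=\cI_P(\cL)\otimes\cI_P(\cL^{\vee})$ lies in ${}^pD^{\leqslant 2}$. The Verdier dual of $\cI$ is $\cI[8]$, so that $\iota^!\cI[2]$ lies in ${}^pD^{\geqslant 4}$. Hence the above group is zero.
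\end{proof}

Consider the classes
$$
\alpha=\varepsilon H_1,\qquad \beta=-\gamma E=\gamma\big(L-H_1-H_2\big),\qquad \zeta=\varepsilon L-[\Delta].
$$
They lie in $\Theta$ by \eqref{equation:low} and Lemmas~\ref{lemma:epsilon} and~\ref{lemma:exceptional}. In particular, they are orthogonal to $\IH^4(P\times P)$. By \eqref{equation:relations}, we have $L(L-H_1-H_2)=-L^2-H_1^2-H_2^2$. So Lemmas~\ref{lemma:table} and~\ref{lemma:square} give
\begin{align*}
\langle\alpha,\alpha\rangle&=\langle\varepsilon,\varepsilon H_1^2\rangle=r, &
\langle\alpha,\beta\rangle&=\langle\varepsilon,\gamma H_1L\rangle=h_1,\\
\langle\alpha,\zeta\rangle&=\langle\varepsilon,\varepsilon H_1L\rangle=r+m, &
\langle\beta,\beta\rangle&=\langle\gamma L,\beta\rangle=-h_1,\\
\langle\zeta,\zeta\rangle&=\langle\varepsilon,\varepsilon L^2\rangle-\langle[\Delta],[\Delta]\rangle=m-2h_1+h_2, &
\langle\zeta,\beta\rangle&=\langle\varepsilon L,\beta\rangle=-h_1.
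\end{align*}
Therefore the Gram matrix of the classes $\alpha+\beta$ and $\zeta-\beta$ is
$$
\begin{pmatrix}
r+h_1 & r+m-h_1\\
r+m-h_1 & m-h_1+h_2
\end{pmatrix}.
$$
By Corollary~\ref{corollary:index}, this matrix is not positive definite. Since $r+h_1>0$, its determinant is at most zero. This is the inequality \eqref{equation:plane}, and Theorem~\ref{theorem:main} follows.

\end{document}
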